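\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{Signature, half-forms, and aspherical complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact aspherical complex surface has non-negative signature, that is, $c_1^2\ge 2c_2$, whenever its fundamental group satisfies a quadratic isoperimetric inequality. If the group is word-hyperbolic, the signature is positive. These results apply to every complex surface that is homotopy equivalent to a closed manifold of non-positive, respectively negative, curvature. We also prove $c_1^2\ge 2c_2$, with no condition on the group, when the universal cover is a bounded domain in $\C^2$. For these classes of surfaces, this answers a question of Albanese, Di Cerbo, and Lombardi. Products of curves attain the bound, and symmetric squares of curves show that it fails under symplectic asphericity alone.
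\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Hirzebruch's theorem, the signature of a compact complex surface is $\sigma=\frac13(c_1^2-2c_2)$. The square $M_g\times M_g$ of a curve of genus $g\ge2$ has signature zero and a contractible universal cover. When we divide it by the exchange of factors to form the symmetric square $SP^2(M_g)$, the signature drops to $1-g$ and the second homotopy group becomes infinite. The purpose of this paper is to show that, for a large class of fundamental groups, negative signature always forces $\pi_2\neq0$.

In their study of symmetric products, Di Cerbo, Dranishnikov, and Jauhari~\cite{DDJ1} showed how closely these spaces imitate non-positively curved manifolds. For a generic curve of genus $g\ge3$, the surface $SP^2(M_g)$ is symplectically aspherical, has a Stein universal cover, and carries a K\"ahler metric of non-positive holomorphic bisectional curvature. Behind that work and its sequel~\cite{DDJ2} lies the problem of deciding which consequences of non-positive curvature follow from asphericity, or from one of its weaker forms. For scalar curvature this leads to the conjectures of Gromov--Lawson and Gromov, proofs of which have since been announced~\cite{OA1,OA2}. Here we study a consequence of non-positive curvature that symmetric squares do not share.

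In K\"ahler geometry, a pointwise computation shows that a surface with a \emph{K\"ahler} metric of non-positive sectional curvature has $\sigma\ge0$; see Zheng~\cite{Zh}. This says nothing about a non-positively curved metric unrelated to the complex structure, and some surfaces have only such metrics~\cite{DC}. For the sign of the Euler characteristic, the curvature assumption was replaced by a large-scale one in the work of Gromov~\cite{Gr}, Cao--Xavier~\cite{CX}, and Jost--Zuo~\cite{JZ}. Chen and Yang~\cite{CY} derived that large-scale assumption from isoperimetric inequalities for the fundamental group. These arguments use only a primitive of the K\"ahler form on the universal cover. They apply equally well to $SP^2(M_g)$, so they cannot determine the sign of $\sigma$.

In the geography of surfaces, Albanese, Di Cerbo, and Lombardi~\cite{ADL} proved that an aspherical surface of general type satisfies $c_2\ge\frac95|\sigma|$, which gives $c_1^2\ge\frac13c_2$. They observed that $\sigma\ge0$ in every example where it has been computed, and they raised the following problem~\cite[Section 2]{ADL}.

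\begin{question}\label{mainq}
Can an aspherical complex surface of general type have negative signature?
\end{question}

We prove the following statements for a compact complex surface $X$, which need not be K\"ahler.
\begin{enumerate}
\item If $X$ is aspherical and $\pi_1(X)$ satisfies a quadratic isoperimetric inequality, then $\sigma(X)\ge0$ (Theorem~\ref{main}). This covers all CAT(0) groups and all automatic groups.
\item If $X$ is aspherical and $\pi_1(X)$ is word-hyperbolic, then $\sigma(X)>0$ (Theorem~\ref{strict}).
\item If the universal cover of $X$ is a bounded domain in $\C^2$, then $\sigma(X)\ge0$ (Theorem~\ref{domain}).
\end{enumerate}
With the Bogomolov--Miyaoka--Yau inequality, (1) confines these aspherical surfaces to the region
\[
2c_2\le c_1^2\le 3c_2 .
\]
Both bounds are attained, by quotients of the bidisc and of the ball respectively. We do not settle Question~\ref{mainq} for arbitrary fundamental groups.

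The proofs rest on one observation. If $\sigma<0$, the $L^2$-index theorem provides a square-integrable holomorphic section of $K^{1/2}$ on the universal cover. Its square is an \emph{integrable} holomorphic $2$-form, and hence a $2$-cycle of finite mass with positive self-intersection. An isoperimetric inequality lets us approximate this cycle by compact ones. The twisted index theorem and the perturbation by a small multiple of an exact form are taken from Gromov~\cite{Gr}. The approximation of summable cycles, and the use of averaged paths in a hyperbolic group, follow ideas of Mineyev~\cite{Mi2,Mi1}. To our knowledge, the passage from half-forms to cycles and the spectral estimate behind (2) are new.

\subsection{Organization}
Section~\ref{prelim} collects the index theorem and the comparison between forms and cochains that we need. In Section~\ref{half}, we construct the integrable holomorphic form (Proposition~\ref{L1}) and treat bounded domains. Section~\ref{quad} deals with quadratic isoperimetric inequalities. There we prove more than (1): if the universal cover is spin and $\sigma<0$, then $\pi_2$ contains a class of positive self-intersection (Theorem~\ref{spheres}).

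Section~\ref{hyp} is devoted to hyperbolic groups. We construct a chain contraction of the universal cover onto an arbitrary geodesic segment. From it we deduce, in every complex dimension at least two, a spectral gap for $\db$ on half-forms (Theorem~\ref{gap}), which implies (2). Section~\ref{geo} gives applications to non-positively curved $4$-manifolds and to entire curves, and returns to symmetric squares. In Section~\ref{open}, we describe what remains open.

\section{Preliminaries}\label{prelim}

We fix notation and state the two outside results on which the main proofs depend.

\subsection{Conventions}
Throughout, $X$ is a compact connected complex manifold of dimension $n$ with a Hermitian metric, $\Gamma=\pi_1(X)$, and $\wt X$ is the universal cover with the lifted metric. The canonical bundle is $K$. We say that $X$ is \emph{aspherical} if $\wt X$ is contractible. The letter $C$ denotes a positive constant that depends only on the data fixed on $X$ and may change from line to line. When $n=2$, Noether's formula gives
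\begin{equation}\label{noether}
\sigma(X)=K^2-8\chi(\mathcal O_X).
\end{equation}

\subsection{The twisted $L^2$-index theorem}
Let $n=2$, and let $E$ be a Hermitian line bundle on $\wt X$ with a unitary connection. The $(0,1)$-part of the connection defines an operator $\db_E$ on $E$-valued $(0,q)$-forms, and hence an elliptic operator
\[
D_E=\db_E+\db_E^*:\Omega^{0,0}(E)\oplus\Omega^{0,2}(E)\to\Omega^{0,1}(E).
\]
If the curvature of $E$ is $\Gamma$-invariant, then a central extension of $\Gamma$ by $U(1)$ acts on $E$ and commutes with $D_E$. Gromov's extension of Atiyah's theorem computes the von Neumann index of $D_E$ by the Riemann--Roch formula. We use the following consequence.

\begin{thm}[{\cite{At}, \cite[Section 2.3]{Gr}}]\label{index}
Suppose that the first Chern form of $E$ is the pullback of a closed form on $X$ with class $\beta\in H^2(X;\R)$. If
\[
\chi(\mathcal O_X)+\tfrac12\,\beta\cdot(\beta-K)>0,
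\]
then $D_E$ has a non-zero square-integrable element in its kernel.
\end{thm}

Since $\wt X$ is complete, there are smooth compactly supported functions $\chi_j$ with $0\le\chi_j\le1$, $\chi_j\to1$ pointwise, and $\sup|d\chi_j|\to0$. Multiplying by them shows that an $L^2$ solution of $D_Eu=0$ is a limit, in the graph norm, of compactly supported smooth sections.

\subsection{Forms and cochains}
Fix a smooth triangulation of $X$ and an order on its vertices. Let $Y$ be the lifted triangulation of $\wt X$, with vertex set $V$ and base vertex $o$. We write $|x-y|$ for the distance in the $1$-skeleton, whose edges have length one. We write $C_p(Y)$ for the finite real simplicial chains, and $\|\cdot\|_1$ for the sum of the absolute values of the coefficients.

A \emph{piecewise smooth form} is a collection of smooth forms on the closed simplices that is compatible with restriction to faces. For a form or section $\Phi$ and a vertex $y$, let $\Phi^\sharp(y)$ be the supremum of $|\Phi|$ over the closed star of $y$. Let $I$ be the map from forms to cochains given by integration over simplices.

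\begin{thm}[{Whitney, Dupont; see \cite[Chapter 2]{Du}}]\label{dupont}
There are a cochain map $W$ from cochains to piecewise smooth forms and an operator $H$ of degree $-1$ on piecewise smooth forms such that
\[
\Phi-WI\Phi=dH\Phi+Hd\Phi .
\]
On each simplex, $|Wc|$ is at most $C$ times the maximum of $|c|$ on the faces of that simplex, and $|H\Phi|$ is at most $C$ times the supremum of $|\Phi|$ on that simplex.
\end{thm}

The bounds are read off from Dupont's formulas. These are the same on every simplex and involve only Whitney forms and radial homotopy operators. We also need a version of Gaffney's Stokes theorem~\cite{Ga}.

\begin{lem}\label{stokes}
Let $\Theta$ be a smooth $k$-form on $\wt X$ with $\Theta$ and $d\Theta$ integrable. Let $\xi$ be a piecewise smooth $(2n-k-1)$-form with $\xi$ and $d\xi$ bounded. Then $\int_{\wt X}d(\Theta\wedge\xi)=0$.
\end{lem}

\begin{proof}
Stokes' theorem, applied simplex by simplex, gives $\int d(\chi_j\Theta\wedge\xi)=0$. Let $j\to\infty$.
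\end{proof}

\section{Half-forms and integrable holomorphic forms}\label{half}

Assume in this section that $\wt X$ is spin. This is automatic when $\pi_2(X)=0$, since then $H^2(\wt X;\Z_2)=0$.

\subsection{Half-forms}
The obstruction to a holomorphic square root of $K_{\wt X}$ is $w_2(\wt X)$. So there is a holomorphic line bundle $L$ on $\wt X$ with $L^2=K_{\wt X}$, and we give it the induced metric. Its sections are called \emph{half-forms}. The square root is unique because $\wt X$ is simply connected. Thus each $\gamma\in\Gamma$ lifts to a holomorphic isometry of $L$, unique up to sign. We choose one lift and denote the translate of a half-form $\phi$ by $\phi_\gamma$, so that $|\phi_\gamma|=|\phi|\circ\gamma^{-1}$.

Now let $n=2$. The conjugate-linear Hodge star is an isometry
\[
\Lambda^{0,2}\otimes L\to K\otimes L^{-1}=L,\qquad \psi\mapsto\psi^\vee,
\]
and the usual formula for $\db^*$ gives $|\db^*\psi|=|\db\psi^\vee|$. Since $\db^2=0$, compactly supported sections satisfy
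\begin{equation}\label{split}
\|D_L(\phi,\psi)\|_2^2=\|\db\phi\|_2^2+\|\db\psi^\vee\|_2^2 .
\end{equation}

\begin{prop}\label{L1}
Let $X$ be a compact complex surface with spin universal cover. If $\sigma(X)<0$, then $\wt X$ carries a non-zero holomorphic $2$-form that is bounded and integrable.
\end{prop}

\begin{proof}
Apply Theorem~\ref{index} to $E=L$, for which $\beta=K/2$. By~\eqref{noether},
\[
\chi(\mathcal O_X)+\tfrac12\beta\cdot(\beta-K)=\chi(\mathcal O_X)-\tfrac18K^2=-\tfrac18\sigma(X)>0 .
\]
Hence $D_L(\phi,\psi)=0$ for some non-zero square-integrable pair. Identity~\eqref{split} extends to this pair by approximation, so $\phi$ and $\psi^\vee$ are holomorphic. One of them, say $s$, is non-zero. It is bounded, by the mean value inequality in the lifts of finitely many charts of $X$. The form $\Omega=s^2$ satisfies $|\Omega|=|s|^2$, so it is bounded and integrable.
\end{proof}

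\subsection{Bounded domains}
Our first application needs no information about $\Gamma$.

\begin{thm}\label{domain}
If the universal cover of a compact complex surface $X$ is biholomorphic to a bounded domain $U\subset\C^2$, then $\sigma(X)\ge0$.
\end{thm}

\begin{proof}
The domain $U$ is spin. By Proposition~\ref{L1}, it suffices to show that a holomorphic form $\Omega=f\,dz_1\wedge dz_2$ on $U$ vanishes if it is integrable for the lifted metric.

The functions $z_1,z_2$ are bounded and holomorphic. By the Cauchy estimates in lifted charts, $dz_1$ and $dz_2$ are bounded for the lifted metric. Therefore $\Omega\wedge d\bar z_1\wedge d\bar z_2$ is integrable, which means that $f$ is Lebesgue integrable on $U$. For the same reason, if $u\in C_c^\infty(\C^2)$, then $\xi=u\,d\bar z_j$ and $d\xi$ are bounded on $U$. Lemma~\ref{stokes} gives $\int_U\Omega\wedge d\xi=0$ for $j=1,2$.

Thus the extension of $f$ by zero satisfies the Cauchy--Riemann equations on $\C^2$ as a distribution. It agrees almost everywhere with an entire function that vanishes outside a compact set, so $f=0$.
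\end{proof}

This applies, for example, to Kodaira fibrations, whose universal covers are bounded domains by simultaneous uniformization; see~\cite{Gri}. For those surfaces the sign of $\sigma$ is classical.

\section{Quadratic isoperimetric inequalities and the signature}\label{quad}

We now turn the form of Proposition~\ref{L1} into a spherical homology class.

\subsection{Summable cycles}
If $\Gamma$ satisfies a quadratic isoperimetric inequality, then there is $A_0>0$ such that
\begin{equation}\label{dehn}
\text{every edge loop of length $\ell$ in $Y$ bounds a $2$-chain $c$ with }\|c\|_1\le A_0\ell^2 .
\end{equation}
This is the only property of $\Gamma$ used in this section. It holds for CAT(0) groups, hyperbolic groups, and automatic groups; see~\cite{BH,Ep}.

A \emph{summable $2$-cycle} is a possibly infinite real $2$-chain $z$ with $\|z\|_1<\infty$ and $\partial z=0$. The next lemma is a version of Mineyev's vanishing theorem for reduced $\ell^1$-homology~\cite{Mi2}. We include its short proof.

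\begin{lem}\label{approx}
Under~\eqref{dehn}, every summable $2$-cycle of $Y$ is a limit of finite $2$-cycles in the norm $\|\cdot\|_1$.
\end{lem}

\begin{proof}
For an integer $r\ge1$, let $B_r$ be the subcomplex spanned by the vertices within distance $r$ of $o$. We claim that a real $1$-cycle $v$ in $B_r$ bounds a finite chain of norm at most $18A_0r\|v\|_1$.

Orient the edges so that the coefficients of $v$ are non-negative. Then $v$ is a positive combination of directed loops, and the norms add. So it is enough to treat one loop, of length $\ell$. If $\ell\le r$, use~\eqref{dehn}. Otherwise, cut the loop into at most $2\ell/r$ arcs of length at most $r$, and join the endpoints to $o$ by geodesics. This writes it as a sum of at most $2\ell/r$ loops of length at most $3r$, and the claim follows from~\eqref{dehn}.

Let $z$ be a summable $2$-cycle, let $z_r$ be its part in $B_r$, and put $m_r=\|z_{r+1}-z_r\|_1$. A triangle with an edge in $B_r$ lies in $B_{r+1}$. Since $\partial z=0$, it follows that $\|\partial z_r\|_1\le3m_r$. By the claim, $\partial z_r=\partial c_r$ for a finite chain $c_r$ with $\|c_r\|_1\le54A_0rm_r$. As $\sum m_r<\infty$, we have $\liminf rm_r=0$. So a subsequence of the finite cycles $z_r-c_r$ converges to $z$.
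\end{proof}

\subsection{Spheres of positive self-intersection}
By the Hurewicz theorem, $\pi_2(X)=H_2(\wt X;\Z)$. For a surface, this group carries the intersection form of the oriented $4$-manifold $\wt X$.

\begin{thm}\label{spheres}
Let $X$ be a compact complex surface whose universal cover is spin and whose fundamental group satisfies a quadratic isoperimetric inequality. If $\sigma(X)<0$, then some $u\in H_2(\wt X;\Z)$ has $u\cdot u>0$. If in addition $\pi_1(X)$ is infinite, then $H_2(\wt X;\Z)$ has positive definite subgroups of every finite rank.
\end{thm}

\begin{proof}
Let $\Omega$ be given by Proposition~\ref{L1}, and put $\Theta=\operatorname{Re}\Omega$. This form is closed, bounded, and integrable, and
\[
\int_{\wt X}\Theta\wedge\Theta=\frac12\int_{\wt X}\Omega\wedge\ov\Omega>0 .
\]
Define a $2$-chain $z$ by giving the triangle $\Delta$ the coefficient $\int\Theta\wedge W\Delta^*$, where $\Delta^*$ is the dual cochain. By the local bound on $W$, we have $\|z\|_1<\infty$, and $\langle c,z\rangle=\int\Theta\wedge Wc$ for every bounded $2$-cochain $c$. If $c$ is the coboundary of a finitely supported cochain, this integral vanishes by Stokes' theorem. So $z$ is a summable cycle.

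If $\Phi$ is a bounded smooth closed $2$-form, then $\Phi-WI\Phi=dH\Phi$, and both $H\Phi$ and $dH\Phi$ are bounded. Lemma~\ref{stokes} gives
\begin{equation}\label{pairing}
\langle I\Phi,z\rangle=\int_{\wt X}\Theta\wedge\Phi .
\end{equation}

By Lemma~\ref{approx}, there are finite cycles $z_j$ converging to $z$. Let $\Phi_j$ be a compactly supported closed form Poincar\'e dual to $z_j$. Applying~\eqref{pairing} first to $\Phi_j$ and then to $\Theta$, we get
\[
\lim_{k\to\infty}z_j\cdot z_k=\langle I\Phi_j,z\rangle=\int\Theta\wedge\Phi_j=\langle I\Theta,z_j\rangle,
\qquad
\lim_{j\to\infty}\langle I\Theta,z_j\rangle=\int\Theta\wedge\Theta .
\]

Next, finite $2$-cycles satisfy $|u\cdot v|\le C\|u\|_1\|v\|_1$. To see this, choose an isotopy of $X$ that moves the $2$-skeleton into general position with respect to itself, and lift it to $\wt X$. A triangle then meets a displaced triangle in at most $C$ points. Since $(z_j)$ is a Cauchy sequence, it follows that $z_j\cdot z_j-z_j\cdot z_k\to0$ as $j,k\to\infty$. Therefore
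\[
\lim_{j\to\infty}z_j\cdot z_j=\int_{\wt X}\Theta\wedge\Theta>0 .
\]

So $H_2(\wt X;\R)$ contains a class of positive square. Approximating its coefficients by rational numbers and clearing denominators, we obtain an integral class $u$ of positive square. If $\Gamma$ is infinite, a finite cycle representing $u$ has infinitely many pairwise disjoint translates. These span positive definite subgroups of every finite rank.
\end{proof}

When $\pi_2(X)=0$, the universal cover is spin and there is no such class $u$. This proves our main result.

\begin{thm}\label{main}
Let $X$ be a compact complex surface with $\pi_2(X)=0$, for instance an aspherical one. If $\pi_1(X)$ satisfies a quadratic isoperimetric inequality, then $\sigma(X)\ge0$. Equivalently, $c_1^2(X)\ge2c_2(X)$, or $K^2\ge8\chi(\mathcal O_X)$.
\end{thm}

\section{Hyperbolic groups and positive signature}\label{hyp}

In this section, $X$ is aspherical of complex dimension $n\ge2$, and $\Gamma$ is word-hyperbolic. To exclude $\sigma=0$, we must rule out half-forms that are only approximately holomorphic. Such a half-form $\phi$ may be spread very thinly, and then $\phi^2$ has too little self-intersection to be of use. We consider instead all the products $\phi\,\phi_\gamma$ together. For each of them we contract $\wt X$ onto a geodesic from $o$ to $\gamma o$.

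\subsection{Contraction onto a geodesic}
The $1$-skeleton of $Y$ is a hyperbolic graph of bounded degree. Write
\[
(u|v)_w=\tfrac12\bigl(|w-u|+|w-v|-|u-v|\bigr).
\]
Fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-thin. This means that points of the sides $[w,u]$ and $[w,v]$ at the same distance $t\le(u|v)_w$ from $w$ are within $\delta$ of each other. In particular, each side lies in the $\delta$-neighborhood of the other two. Put
\[
R=10\delta,\qquad T=5R .
\]

Let $G$ be a geodesic between two vertices $a$ and $b$. The \emph{height} $\nu(y)$ of a point $y$ is its distance to $G$. For each vertex outside $G$, choose a neighbor whose height is smaller by one. Iterating this choice gives a geodesic from any vertex $y$ down to $G$, which we call its \emph{descending path}. For $m\ge0$, let $q_m(y)$ be the vertex of this path at height $\min\{mT,\nu(y)\}$. Then $q_mq_{m+1}=q_m$ and $q_0(y)\in G$.

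\begin{lem}\label{descend}
\begin{enumerate}
\item If $x$ lies on the descending path of $y$ and $g\in G$, then $|y-x|+|x-g|\le|y-g|+2\delta$.
\item If $|y-y'|\le4R$ and $\nu(y),\nu(y')\ge(m+1)T$, then $|q_my-q_my'|\le R$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $p=q_0y$ and $p'=q_0y'$.

(1) The point of the descending path at height $(y|g)_p$ is within $\delta$ of $G$. So $(y|g)_p\le\delta$, and
\[
|y-x|+|x-g|\le|y-p|+|p-g|\le|y-g|+2\delta .
\]

(2) Let $k=\max\{mT,2\delta+1\}$, and let $x,x'$ be the points at height $k$ on the two descending paths. We have $(y|y')_p\ge(m+1)T-2R\ge k$. Hence $x$ is within $\delta$ of a point $u$ of a geodesic $[p,y']$. Since $\nu(u)>\delta$, the point $u$ is not within $\delta$ of $[p,p']\subset G$. So it is within $\delta$ of a point $v$ on the descending path of $y'$. Then $|\nu(v)-k|\le2\delta$, whence $|v-x'|\le2\delta$ and $|x-x'|\le4\delta$. This settles the case $m\ge1$. For $m=0$ it gives $|p-p'|\le4\delta+2(2\delta+1)\le R$.
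\end{proof}

For a constant $A$, define
\[
J(y,a)=\{x\in V:\ |y-x|+|x-a|\le|y-a|+A\}.
\]

\begin{prop}\label{contraction}
There are constants $A,C>0$ and $0<\lambda<1$ with the following property. For all vertices $a,b$, there are linear maps $h:C_p(Y)\to C_{p+1}(Y)$, $p\ge1$, such that:
\begin{enumerate}
\item $\partial h+h\partial$ is the identity on $C_p(Y)$ for $p\ge2$;
\item if $\Delta$ is a simplex in the closed star of $y$, and $\Delta'$ is a simplex with a vertex $x$, then the coefficient of $\Delta'$ in $h\Delta$ has absolute value at most $C\lambda^{|y-x|}$, and it is zero unless $x\in J(y,a)\cap J(y,b)$.
\end{enumerate}
\end{prop}

\begin{proof}
We move the vertices toward $G$ at random, in such a way that neighbors soon merge, and then take the average. All constants below are independent of $a$ and $b$.

\emph{Step 1: random maps.}
Give the vertices independent labels, uniformly distributed in $[0,1]$. Let $S_m$ be the set of vertices of height $mT$. For $m\ge0$, define $r_m:V\to V$ as follows. If $\nu(y)<(m+1)T$, put $r_my=y$. Otherwise, let $r_my$ be the vertex with the smallest label in $S_m\cap B(q_my,R)$, where $B$ denotes a closed ball. Set
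\[
P_m=r_m\circ r_{m+1}\circ r_{m+2}\circ\cdots .
\]
This makes sense because each vertex is fixed by $r_k$ for all large $k$. If $\nu(y)<(m+1)T$, then $P_my=y$. We claim that
\begin{equation}\label{track}
\nu(y)\ge(m+1)T\quad\Longrightarrow\quad P_my\in S_m\ \text{ and }\ |P_my-q_my|\le2R .
\end{equation}
If $\nu(y)<(m+2)T$, then $P_my=r_my$ and the claim is clear. Otherwise, by descending induction, $P_{m+1}y$ lies in $S_{m+1}$ within $2R$ of $q_{m+1}y$. Lemma~\ref{descend}(2) gives $|q_mP_{m+1}y-q_my|\le R$, and~\eqref{track} follows. In all cases, $|P_my-q_my|\le T$.

Adjacent vertices $y,y'$ satisfy $|q_my-q_my'|\le2T+1$. Indeed, either Lemma~\ref{descend}(2) applies, or both heights are at most $(m+1)T$. Hence, if $\Delta$ is a simplex with a vertex $y_0$, then $P_m$ maps the vertices of $\Delta$ into $B(q_my_0,3T+1)$. Likewise, $q_0P_0$ maps them into $G\cap B(q_0y_0,3T+1)$, a set of diameter less than $7T$.

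Define $P_{-1}y\in G$ by taking $q_0P_0y$ and rounding its distance from $a$ down to a multiple of $7T$. Then $P_{-1}$ takes at most two values on the vertices of any simplex. With the convention $q_{-1}=q_0$, we have for all $m\ge-1$
\begin{equation}\label{ball}
P_m(\Delta)\cup P_{m+1}(\Delta)\subset B(q_my_0,11T).
\end{equation}

\emph{Step 2: merging.}
Let $M$ be the largest integer such that all vertices of $\Delta$ have height at least $MT$. For $0\le k\le M-2$, let $\mathcal E_k$ be the event that $q_ky_0$ has the smallest label in $S_k\cap B(q_ky_0,2R)$. These events are independent, because the sets $S_k$ are disjoint. Each fails with probability at most $\theta=1-1/N$, where $N\ge2$ bounds the number of vertices in a ball of radius $2R$.

Let $y$ be any vertex of $\Delta$. By~\eqref{track} and Lemma~\ref{descend}(2), the vertices $P_{k+1}y$ and $q_{k+1}y_0$ of $S_{k+1}$ are within $3R$ of each other. Another application of Lemma~\ref{descend}(2) gives $|q_kP_{k+1}y-q_ky_0|\le R$. So the set from which $P_ky$ is selected contains $q_ky_0$ and lies in $S_k\cap B(q_ky_0,2R)$. On the event $\mathcal E_k$, therefore, $P_ky=q_ky_0$ for every vertex $y$ of $\Delta$. Then $P_m$ is constant on $\Delta$ for all $-1\le m\le k$.

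\emph{Step 3: prisms.}
Let $Y'\supset Y$ be the simplicial complex whose simplices are the subsets of $V$ of diameter at most $22T$. We use oriented chains, so a simplex with a repeated vertex is zero. For a simplex of $Y$ with its vertices in the fixed order, put
\[
\Pi_m[y_0,\dots,y_p]=\sum_{i=0}^p(-1)^i\,[P_my_0,\dots,P_my_i,P_{m+1}y_i,\dots,P_{m+1}y_p].
\]
By~\eqref{ball}, this is a chain in $Y'$. The usual prism identity reads
\[
\partial\Pi_m+\Pi_m\partial=(P_{m+1})_*-(P_m)_* .
\]
If $m>M$, then both maps fix the vertices of $\Delta$, and $\Pi_m\Delta=0$. So $\Pi=\sum_{m\ge-1}\Pi_m$ is well defined. Since $(P_{-1})_*$ vanishes in degrees $p\ge2$, the map $\partial\Pi+\Pi\partial$ is the inclusion $C_p(Y)\to C_p(Y')$ in those degrees.

If $p\ge1$ and both $P_m$ and $P_{m+1}$ are constant on $\Delta$, then again $\Pi_m\Delta=0$. By Step 2,
\begin{equation}\label{prob}
\mathbb P(\Pi_m\Delta\ne0)\le\theta^{M-m-2}\qquad(-1\le m\le M,\ p\ge1).
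\end{equation}

\emph{Step 4: return to $Y$.}
There is a chain map $\kappa:C_*(Y')\to C_*(Y)$, equal to the identity on $C_*(Y)$, that sends each simplex to a chain of bounded norm supported within a bounded distance of it. It is constructed by induction on dimension, by filling the image of the boundary of each new simplex in the contractible complex $Y$. The fillings can be chosen with uniform bounds. Indeed, up to $\Gamma$ there are finitely many balls of a given radius, and the cycles in each form a finite-dimensional space.

Let $h$ be the expectation of $\kappa\Pi$. For each $\Delta$, the chain $\kappa\Pi\Delta$ takes finitely many values, so $h\Delta$ is a finite chain. Property (1) follows from Step 3.

The chain $\kappa\Pi_m\Delta$ has bounded norm and is supported in $B(q_my_0,C_1)$ for a constant $C_1$. Since $|y-y_0|\le1$, Lemma~\ref{descend}(1) gives the support condition in (2) with $A=2\delta+2C_1+2$. Finally, $|y_0-q_my_0|\le(M+1-m)T$. So $\Delta'$ can occur in $\kappa\Pi_m\Delta$ only when
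\[
(M+1-m)T\ge|y-x|-C_1-1 .
\]
Summing~\eqref{prob} over these $m$ gives the bound in (2), with $\lambda=\theta^{1/T}$.
\end{proof}

\subsection{A spectral gap for half-forms}
With $A$ and $\lambda$ as above, define
\[
w(y,x)=\begin{cases}\lambda^{|y-x|}&\text{if }x\in J(y,o),\\ 0&\text{otherwise,}\end{cases}
\qquad
w_\gamma(y,x)=\sqrt{w(y,x)\,w(\gamma^{-1}y,\gamma^{-1}x)} .
\]
Thus $w_\gamma(y,x)$ equals $\lambda^{|y-x|}$ for $x\in J(y,o)\cap J(y,\gamma o)$, and is zero otherwise. Every $x\in J(y,o)$ is within $A/2+\delta$ of a fixed geodesic $[y,o]$. So at most $C$ such vertices lie at any given distance from $y$, and
\begin{equation}\label{row}
\sum_xw_\gamma(y,x)\le\sum_xw(y,x)\le C\qquad\text{for all }y\in V .
\end{equation}

Let $h_\gamma$ be the map of Proposition~\ref{contraction} for $a=o$ and $b=\gamma o$, and let $h_\gamma^*$ be its transpose on cochains. On smooth forms of degree at least $2$, define
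\[
Q_\gamma=H+Wh_\gamma^*I .
\]
Theorem~\ref{dupont} and Proposition~\ref{contraction} give
\begin{equation}\label{homotopy}
\Phi=dQ_\gamma\Phi+Q_\gamma d\Phi,
\qquad
(Q_\gamma\Phi)^\sharp(y)\le C\sum_xw_\gamma(y,x)\,\Phi^\sharp(x),
\end{equation}
with $C$ independent of $\gamma$. By~\eqref{row}, $Q_\gamma$ takes bounded forms to bounded forms.

The fact that $w_\gamma$ is a geometric mean of two weights yields the following estimate.

\begin{lem}\label{four}
For non-negative functions $f_1,\dots,f_4\in\ell^2(V)$,
\[
\sum_{\gamma\in\Gamma}\ \sum_{x,y\in V}w_\gamma(y,x)\,f_1(y)f_2(\gamma^{-1}y)\,f_3(x)f_4(\gamma^{-1}x)\le C\prod_{i=1}^4\|f_i\|_2 .
\]
\end{lem}

\begin{proof}
For $i=1,2$, put $F_i(x)=\sum_yw(y,x)f_i(y)^2$. By~\eqref{row}, $\sum_xF_i(x)\le C\|f_i\|_2^2$. The Cauchy--Schwarz inequality in $y$ bounds the left-hand side by
\[
\sum_{\gamma,x}\sqrt{F_1(x)}\,f_3(x)\cdot\sqrt{F_2(\gamma^{-1}x)}\,f_4(\gamma^{-1}x).
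\]
Since $\Gamma$ acts freely on $V$, this is at most $\bigl(\sum\sqrt{F_1}\,f_3\bigr)\bigl(\sum\sqrt{F_2}\,f_4\bigr)$. Apply the Cauchy--Schwarz inequality to each factor.
\end{proof}

\begin{thm}\label{gap}
Let $X$ be a compact aspherical complex manifold of dimension $n\ge2$ with word-hyperbolic fundamental group. There is $c>0$ such that
\[
\|\db\phi\|_2\ge c\,\|\phi\|_2
\]
for every compactly supported smooth half-form $\phi$ on $\wt X$.
\end{thm}

\begin{proof}
Let $\Box$ be the Dolbeault Laplacian of $L$, which is essentially self-adjoint because $\wt X$ is complete. Let $0<\varepsilon\le1$, and suppose that a half-form $\phi$ with $\|\phi\|_2=1$ lies in the spectral subspace of $\Box$ for $[0,\varepsilon^2]$. It suffices to prove that $\varepsilon\ge1/C$.

For every $k\ge0$, we have $\|\Box^k\phi\|_2\le1$ and $\|\Box^k\db\phi\|_2=\|\db\Box^k\phi\|_2\le\varepsilon$. Put $f=\phi^\sharp$ and $g=(\db\phi)^\sharp$. Interior elliptic estimates and the Sobolev inequality hold uniformly on $\wt X$. They show that $\phi$ is smooth and that, in $\ell^2(V)$,
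\begin{equation}\label{fg}
\|f\|_2\le C,\qquad\|g\|_2\le C\varepsilon .
\end{equation}

For $\gamma\in\Gamma$, consider the $(n,0)$-form $\Omega_\gamma=\phi\,\phi_\gamma$. Since $d\Omega_\gamma=\db\Omega_\gamma$,
\[
\Omega_\gamma^\sharp(y)\le f(y)f(\gamma^{-1}y),\qquad
(d\Omega_\gamma)^\sharp(y)\le C\bigl(g(y)f(\gamma^{-1}y)+f(y)g(\gamma^{-1}y)\bigr).
\]
In particular, $\Omega_\gamma$ and $d\Omega_\gamma$ are bounded and integrable. As $n\ge2$, we may apply~\eqref{homotopy} to $\ov\Omega_\gamma$. Both $Q_\gamma\ov\Omega_\gamma$ and its differential $\ov\Omega_\gamma-Q_\gamma d\ov\Omega_\gamma$ are bounded. So Lemma~\ref{stokes} gives
\[
\int\Omega_\gamma\wedge\ov\Omega_\gamma=\pm\int d\Omega_\gamma\wedge Q_\gamma\ov\Omega_\gamma+\int\Omega_\gamma\wedge Q_\gamma d\ov\Omega_\gamma .
\]
The left-hand side is a fixed non-zero multiple of $\int|\Omega_\gamma|^2$. By~\eqref{homotopy},
\[
\int_{\wt X}|\Omega_\gamma|^2\le C\sum_{x,y}w_\gamma(y,x)\Bigl((d\Omega_\gamma)^\sharp(y)\,\Omega_\gamma^\sharp(x)+\Omega_\gamma^\sharp(y)\,(d\Omega_\gamma)^\sharp(x)\Bigr).
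\]
Now sum over $\gamma$. The right-hand side is bounded by four sums of the type in Lemma~\ref{four}, each with one factor $g$ and three factors $f$. By~\eqref{fg},
\[
\sum_\gamma\int_{\wt X}|\Omega_\gamma|^2\le C\varepsilon .
\]

On the other hand, $\rho=\sum_\gamma|\phi_\gamma|^2$ descends to a function on $X$ with integral $1$. Therefore
\[
\sum_\gamma\int_{\wt X}|\Omega_\gamma|^2=\int_{\wt X}|\phi|^2\rho=\int_X\rho^2\ge\frac1{\operatorname{vol}(X)} .
\]
The last two inequalities give $\varepsilon\ge1/C$.
\end{proof}

\begin{rem}
The theorem fails for $n=1$, because zero belongs to the spectrum of the Dirac operator of the hyperbolic plane. In the proof, this corresponds to the fact that $P_{-1}$ kills triangles but not edges.
\end{rem}

\subsection{The strict inequality}
We now combine the gap with Gromov's perturbation argument.

\begin{thm}\label{strict}
A compact aspherical complex surface with word-hyperbolic fundamental group has positive signature.
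\end{thm}

\begin{proof}
We first check that $X$ is projective. By the classification in~\cite[Section 2]{ADL}, an aspherical surface that is not of general type falls into one of three cases. It is of class VII with $\sigma=-b_2<0$, or it is an Inoue--Bombieri surface, or it is finitely covered by a torus or by an elliptic bundle over a curve of positive genus. Theorem~\ref{main} excludes the first case. In the other cases $\Gamma$ contains $\Z^2$, so it is not hyperbolic. Hence $X$ is of general type, and it carries a K\"ahler form $\omega$.

Let $\wt\omega$ be the lift of $\omega$, and let $e\in\Gamma$ be the identity. By~\eqref{homotopy}, $\eta=Q_e\wt\omega$ is a bounded, real, piecewise smooth primitive of $\wt\omega$. Let $\eta'$ be any smooth real primitive. Since $\wt X$ is simply connected, $\eta'=\eta+dF$ for a continuous piecewise smooth real function $F$.

For $t>0$, let $E_t$ be the bundle $L$ with the connection $\nabla-2\pi it\eta'$, where $\nabla$ is the Chern connection. Then
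\[
e^{-2\pi itF}\,D_{E_t}\,e^{2\pi itF}=D_L+tZ,
\]
where $Z$ is a bundle map with pointwise norm at most $C|\eta|$. By~\eqref{split} and Theorem~\ref{gap}, we have $\|D_Lu\|_2\ge c\|u\|_2$ for compactly supported smooth $u$, and hence for compactly supported Lipschitz $u$. So, for small $t$,
\[
\|D_{E_t}u\|_2\ge\tfrac c2\|u\|_2
\]
for all compactly supported smooth $u$. Thus $D_{E_t}$ has no square-integrable kernel.

The first Chern form of $E_t$ descends to $X$ and has class $\beta=K/2+t[\omega]$. Theorem~\ref{index} and~\eqref{noether} now give
\[
0\ge\chi(\mathcal O_X)+\tfrac12\beta\cdot(\beta-K)=-\tfrac18\sigma(X)+\tfrac12t^2[\omega]^2 .
\]
Since $[\omega]^2>0$, we conclude that $\sigma(X)>0$.
\end{proof}

\section{Geography, curvature, and symmetric squares}\label{geo}

We draw some consequences, and then test the hypotheses on symmetric squares.

\subsection{Applications}
The first consequence gives optimal bounds on the Chern slope.

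\begin{cor}\label{slope}
Let $X$ be a compact aspherical complex surface whose fundamental group satisfies a quadratic isoperimetric inequality. Then either $c_1^2=c_2=0$, or $X$ is of general type and
\[
0<2c_2\le c_1^2\le3c_2 .
\]
\end{cor}

\begin{proof}
By~\cite[Theorem 1.4]{ADL}, either $X$ is of class VII with $\sigma<0$, or $c_2=\sigma=0$, or $X$ is of general type with $c_2>0$. Theorem~\ref{main} excludes the first case and gives the lower bound in the last. The upper bound is the Bogomolov--Miyaoka--Yau inequality~\cite[Chapter VII]{BHPV}.
\end{proof}

In the next statement, the Riemannian metric is unrelated to the complex structure.

\begin{cor}
Let $M$ be a closed oriented Riemannian $4$-manifold that has an orientation-preserving homotopy equivalence to a compact complex surface. If $M$ has non-positive sectional curvature, then $\sigma(M)\ge0$. If $M$ has negative sectional curvature, then $\sigma(M)>0$.
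\end{cor}

\begin{proof}
The manifold $M$ is aspherical by the Cartan--Hadamard theorem. Its fundamental group is CAT(0) in the first case and hyperbolic in the second. Apply Theorems~\ref{main} and~\ref{strict}.
\end{proof}

In particular, no closed negatively curved $4$-manifold of signature zero is homotopy equivalent to a compact complex surface. The non-existence of complex structures was known for constant negative curvature, by harmonic map methods; see~\cite{CT}.

We also obtain the Green--Griffiths--Lang conjecture for the surfaces considered here.

\begin{cor}
Let $X$ be an aspherical surface of general type whose fundamental group satisfies a quadratic isoperimetric inequality. Then the images of all non-constant holomorphic maps $\C\to X$ lie in a finite union of algebraic curves.
\end{cor}

\begin{proof}
By Corollary~\ref{slope}, $c_1^2>c_2$. On a surface of general type with this property, every entire curve lies in an algebraic curve, by McQuillan~\cite{McQ}. Such a curve has geometric genus at most one. There are finitely many of these, by Bogomolov~\cite{Bo}.
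\end{proof}

\subsection{Symmetric squares}
By Macdonald~\cite{Mac}, the surface $SP^2(M_g)$ has $b_1=2g$, $b_2=\binom{2g}2+1$, and $p_g=\binom g2$. Hence
\[
\sigma=1-g,\qquad c_2=(g-1)(2g-3),\qquad c_1^2=(g-1)(4g-9).
\]
Its fundamental group $\Z^{2g}$ satisfies a quadratic isoperimetric inequality. For a generic curve of genus $g\ge3$, it has an aspherical K\"ahler form, a Stein universal cover, and a K\"ahler metric of non-positive holomorphic bisectional curvature~\cite[Sections 4 and 5]{DDJ1}. So these three properties together cannot replace the condition $\pi_2=0$ in Theorem~\ref{main}. As $g\to\infty$, the slope $c_1^2/c_2$ tends to $2$ from below.

For odd $g\ge3$, the universal cover is spin~\cite[Section 9]{DDJ1}. Theorem~\ref{spheres} then shows that $\pi_2(SP^2(M_g))$ has positive definite subgroups of every rank.

\begin{rem}
For $g\ge2$, the reduced homology of the universal cover of $SP^2(M_g)$ is concentrated in degree two. Tensoring its chain complex with the fraction field of $\Z[\Z^{2g}]$ shows that $\pi_2$ has rank $c_2=(g-1)(2g-3)$ over this ring. So it is not a cyclic module for $g\ge3$, contrary to a statement in~\cite[Section 3.3]{DDJ1}. The applications in that paper use only that $\pi_2$ is infinite, and they are unaffected.
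\end{rem}

\section{Beyond the isoperimetric hypothesis}\label{open}

The hypothesis on $\Gamma$ enters Theorem~\ref{main} only through Lemma~\ref{approx}. Our proof therefore shows that the universal cover of any aspherical surface with $\sigma<0$ must contain a summable $2$-cycle that is not a limit of finite cycles. In other words, the reduced $\ell^1$-homology of its fundamental group must be non-zero in degree two. We have not been able to exclude this. By Proposition~\ref{L1}, a negative answer to the next question would settle Question~\ref{mainq} completely.

\begin{question}
Can the universal cover of a compact aspherical complex surface carry a non-zero integrable holomorphic $2$-form?
\end{question}

The upper bound in Corollary~\ref{slope} is attained only by ball quotients. Theorem~\ref{strict} shows that a surface attaining the lower bound cannot have a hyperbolic fundamental group. This suggests a uniformization statement at the lower end as well.

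\begin{question}
Is every aspherical surface of general type with $c_1^2=2c_2$ a quotient of the bidisc?
\end{question}

\end{document}
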